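\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ol}{\overline}

\title[Prescribed embedded singular spectrum]{One dimensional Schr\"odinger operators with prescribed embedded singular spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which singular measures can be embedded in the absolutely continuous spectrum of a half line Schr\"odinger operator with a power decaying potential. Let $1/2<\alpha\le1$. A finite measure is, up to an arbitrarily small error in total variation, the singular part of the spectral measure for a potential with $|V(x)|\le x^{-\alpha+o(1)}$ if and only if its packing dimension is at most $2(1-\alpha)$. When the decay is measured in mean square, the same condition describes the possible singular spectral types exactly.
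\end{abstract}
\maketitle

\section{Introduction}

We consider the Schr\"odinger operator
\[
H_Vu=-u''+V(x)u,\qquad x>0,
\]
with the boundary condition $u(0)=0$. All potentials are real, bounded and continuous. Let $u(x,E)$ solve $H_Vu=Eu$ with $u(0)=0$, $u'(0)=1$. Let $\rho$ be the spectral measure, so that $f\mapsto\int f(x)u(x,E)\,dx$ is unitary onto $L^2(\rho)$. We write $\rho_s$ for the singular part of $\rho$ on $(0,\infty)$.

If $V(x)=O(x^{-\alpha})$ with $\alpha>1/2$, or merely $V\in L^2$, the absolutely continuous spectrum is $[0,\infty)$ \cite{CK,R98,DKi}. Our subject is the singular spectrum that can be embedded in it.

Embedded eigenvalues can be prescribed at will. Naboko \cite{N} and Simon \cite{S} obtained dense sets of them with $|V(x)|\le h(x)/(1+x)$, where $h\to\infty$ arbitrarily slowly, and Simon's construction allows any countable set. The gluing method of Jitomirskaya and Liu \cite{JL} carried this to other models \cite{LO}. Liu and Lyu \cite{LL} used it to embed every countable subset of $(-2,2)$ for the discrete operator. See \cite{CLL} for sharp constants in the case of one eigenvalue.

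Earlier work on more general singular measures is as follows (see also the survey \cite{DK}). Denisov \cite{D03} found $L^2$ potentials with embedded singular continuous spectrum, and Killip and Simon \cite{KS} showed that for $V\in L^2$ the singular part is essentially unrestricted. Faster decay does restrict it. Remling \cite{R00} proved that if $V=O(x^{-\alpha})$, then the WKB asymptotics hold off a set of Hausdorff dimension at most $2(1-\alpha)$. Kriecherbauer and Remling \cite{KR} showed that this exceptional set can have that dimension. Denisov and Kupin \cite{DKu} constructed singular continuous components of dimension $d$ with $\int_x^\infty V^2=O(x^{d-1+\varepsilon})$. Kiselev \cite{Ki} constructed one with $|V(x)|\le h(x)/(1+x)$. In that example the measure is an outcome of the construction and cannot be chosen beforehand.

This leaves the question which \cite{S,LL} answer for eigenvalues: given an arbitrary singular measure, how fast can a potential that embeds it decay?

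The obstacle is the pointwise bound. Suppose that the measure occupies $N$ intervals of length $1/x$. Near the point $x$, the potential has to contain $N$ oscillations, each of amplitude about $1/x$. Their sum has size $\sqrt N/x$ in mean square, but it can be as large as $N/x$ where the phases line up. These phases are dictated by the measure, so they are not at our disposal.

We overcome this by multiplying the spectral measure by random functions $e^h$. Each $h$ is small on the support of the singular part, and its conjugate function equals an independent random constant on each cluster of that support. Thus the singular part hardly changes, while the oscillations attached to different clusters receive independent phases. Two estimates make this work for the nonlinear inverse problem. First, turning all the phases by $\pi$ reverses the sign of the Krein coefficient, so its mean vanishes up to a tiny error. Second, the gaps between the clusters keep the local density of states from concentrating, which leads to a self-improving concentration inequality.

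Several ingredients come from elsewhere. The use of Krein systems for embedded singular spectrum is due to Denisov \cite{D03}. The deformation $\sigma\mapsto e^h\sigma$ is the spectral side of the Toda and KdV flows, and random phases are the classical way to flatten a trigonometric sum. Inequality \eqref{entropy} is in the spirit of the entropy function of Bessonov and Denisov \cite{BD}. The proof of Theorem \ref{thm2} follows the approach of \cite{D03,DKu} for part (ii), and part (i) uses a local version of the argument of \cite{DKi}.

Let $\mathcal V_\alpha$ be the class of potentials with $V(x)=O(x^{-\alpha'})$ for every $\alpha'<\alpha$. For $\alpha>1/2$, let $\mathcal W_\alpha\supset\mathcal V_\alpha$ be the class with $\int_x^\infty V^2=O(x^{1-2\alpha'})$ for every $\alpha'<\alpha$. The packing dimension $\dim_P\nu$ of a measure is the infimum of the packing dimensions of the Borel sets that carry it. A set is \emph{porous} if, for some $c>0$, every interval $I$ with $|I|\le1$ contains an interval of length $c|I|$ that misses the set.

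\begin{theorem}\label{thm1}
Let $1/2<\alpha\le1$, and let $\nu$ be a finite measure on $(0,\infty)$ with $\dim_P\nu\le2(1-\alpha)$. Then for any $\varepsilon>0$ there exist a compact set $K\subset(0,\infty)$ with $\nu((0,\infty)\setminus K)<\varepsilon$ and a potential $V\in\mathcal V_\alpha$ such that $H_V\ge0$ and
\[
d\rho_s=f\,1_K\,d\nu,\qquad |f-1|\le\varepsilon .
\]
If $\nu$ is supported on a porous compact subset of $(0,\infty)$ of upper box dimension at most $2(1-\alpha)$, then $K$ can be taken to be that set.
\end{theorem}

\begin{theorem}\label{thm2}
Let $1/2<\alpha\le1$.
\begin{enumerate}
\item[(i)] If $V\in\mathcal W_\alpha$, then $\dim_P\rho_s\le2(1-\alpha)$.
\item[(ii)] If $\nu$ is a finite measure on $(0,\infty)$ with $\dim_P\nu\le2(1-\alpha)$, then there exists $V\in\mathcal W_\alpha\cap\mathcal V_{2\alpha-1}$ such that $H_V\ge0$ and $\rho_s$ has the same null sets as $\nu$.
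\end{enumerate}
\end{theorem}

The condition $\dim_P\nu\le d$ is preserved by limits in total variation. Hence Theorems \ref{thm1} and \ref{thm2}(i) give the following.

\begin{corollary}
Let $1/2<\alpha\le1$. A finite measure $\nu$ on $(0,\infty)$ is a limit in total variation of measures $\rho_s$ with $V\in\mathcal V_\alpha$ if and only if $\dim_P\nu\le2(1-\alpha)$.
\end{corollary}

For example, the middle thirds Cantor measure on $[1,2]$ is equivalent to $\rho_s$ for some $V\in\mathcal V_\alpha$ with $\alpha=1-\frac{\log2}{2\log3}$, and for no larger $\alpha$. Theorem \ref{thm2} lists all singular spectral types in each class $\mathcal W_\alpha$, and also in $\mathcal V_1$.

We do not know whether the set of small measure in Theorem \ref{thm1} has to be discarded for general $\nu$ when $\alpha<1$. We do not treat the endpoint class $V=O(x^{-\alpha})$ when $\dim_P\nu=2(1-\alpha)$. Nor do we treat the discrete operator, whose spectral measures obey additional nonlinear constraints.

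\section{Some basic lemmas}

Let $dm=d\lambda/2\pi$ and $e_t(\lambda)=e^{i\lambda t}$. The \emph{spectrum} of a function $f=\int\hat f(s)e_s\,ds$ is the support of $\hat f$. Let $PW_t$ be the space of $L^2$ functions with spectrum in $[0,t]$, and let $H^2,H^\infty$ be the Hardy spaces of the upper half plane $\C_+$. For real $f\in L^2$, the conjugate function $\tilde f$ is the real function with $f+i\tilde f\in H^2$. For $z=x+iy\in\C_+$, let $\Po_z[f]$ be the Poisson integral of $f$, and put
\[
k_z(\lambda)=\frac1{i(\lambda-z)} .
\]
We will often use that $\int Yk_z\,dm=Y(z)$ and $\int\ol Yk_z\,dm=\int YZ\,dm=0$ for $Y,Z\in H^2$.

A positive even measure $\sigma=m+\tau$ on $\R$ is called \emph{admissible} if $\int(1+\lambda^2)\,d|\tau|<\infty$ and the density $w=d\sigma_{ac}/dm$ satisfies $\log w\in L^1$. The norm $\|\cdot\|_\sigma$ of $L^2(\sigma)$ is then equivalent to $\|\cdot\|_m$ on each $PW_t$. The first lemma collects standard facts of Krein's theory, for the real $C^2$ accelerant $\int e_s\,d\tau$.

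\begin{lemma}[see \cite{D06}]\label{krein}
Let $\sigma$ be admissible and $t\ge0$. There are unique functions $P_*=P_*(t,\cdot)\in1+PW_t$ and $P=P(t,\cdot)\in e_t+PW_t$ such that for all $Y\in PW_t$,
\begin{align}
\int Y\,\ol{(P_*-1)}\,dm+\int Y\ol{P_*}\,d\tau&=0,\label{o1}\\
\int Y\,\ol{(P-e_t)}\,dm+\int Y\ol P\,d\tau&=0.\label{o2}
\end{align}
One has $P=e_t\ol{P_*}$ on $\R$ and $|P|\le|P_*|$ in $\C_+$. Moreover,
\begin{equation}\label{ode}
\partial_tP=i\lambda P-AP_*,\quad\partial_tP_*=-AP,\quad\text{where }A(t)=\int\ol P\,d\tau\in\R .
\end{equation}
Let $a(x)=2A(2x)$ and $V=a^2+a'$. If $V$ is bounded, the spectral measure of $H_V$ is given by
\begin{equation}\label{rho}
\int f\,d\rho=2\int f(\lambda^2)\lambda^2\,d\sigma(\lambda).
\end{equation}
\end{lemma}

Fix $t$. For $z\in\C_+$ define
\[
U(z)=1+\int k_z\ol{P_*}\,d\tau,\quad W(z)=\int k_z\ol P\,d\tau,\quad G=P_*U-\tfrac12,\quad M=P_*W .
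\]
If $Z\in\C+\C e_t+PW_t$, then $(Z-Z(z))k_z\in PW_t$. Inserting this function in \eqref{o1} and \eqref{o2} gives
\begin{align}
Z(z)(U(z)-1)&=\int Zk_z\ol{(P_*-1)}\,dm+\int Zk_z\ol{P_*}\,d\tau,\label{idU}\\
Z(z)W(z)&=\int Zk_z\ol{(P-e_t)}\,dm+\int Zk_z\ol P\,d\tau.\label{idW}
\end{align}

\begin{lemma}\label{GM}
For $z=x+iy\in\C_+$,
\begin{equation}\label{reG}
\re G(z)=y\,\|k_zP\|_\sigma^2>0,\qquad|G(z)-\tfrac12|\le|M(z)| .
\end{equation}
For every $Z\in PW_t$,
\begin{equation}\label{entropy}
|Z(z)|^2\,|G(z)+\tfrac12|^2\le\frac2y\,e^{-\Po_z[\log w]}\,\|Z\|_\sigma^2\,(\re G(z))^2 .
\end{equation}
\end{lemma}

\begin{proof}
Take $Z=P_*$ in \eqref{idU} and $Z=P$ in \eqref{idW}. This gives
\[
G(z)-\tfrac12=\int(|P|^2-1)k_z\,dm+\int|P|^2k_z\,d\tau=P(z)W(z).
\]
Since $\re k_z=y|k_z|^2$ and $|P(z)|\le|P_*(z)|$, we obtain \eqref{reG}.

For $Z\in PW_t$, \eqref{idU} reads $Z(z)U(z)=\int Zk_z\ol{P_*}\,d\sigma$. Hence $|Z(z)U(z)|^2\le\|Z\|_\sigma^2\re G(z)/y$. By Jensen's inequality and the subharmonicity of $\log|P_*|$,
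\[
2\re G(z)\ge\Po_z[|P_*|^2w]\ge|P_*(z)|^2e^{\Po_z[\log w]} .
\]
These two bounds imply \eqref{entropy}.
\end{proof}

\begin{lemma}\label{var}
Let $h$ be real, even, continuous and compactly supported. Let a dot denote the derivative at $s=0$ along the family $e^{sh}\sigma$, and a prime the derivative in $t$. Then
\[
|\dot A|\le\int|h||P|^2d\sigma,\qquad|\dot A'|\le\int(|\lambda|+2|A|)|h||P|^2d\sigma,
\]
and $|\dot M(z)|\le\int|h||P|\,g_z\,d\sigma$, where $g_z$ does not depend on $h$ and $\|g_z\|_\sigma^2\le4\re G(z)/\im z$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $PW_t$ in $L^2(\sigma)$. The relations \eqref{o1}, \eqref{o2} are uniquely solvable Fredholm equations, so we may differentiate them. This yields $\dot P_*=-\Pi(hP_*)$ and $\dot P=-\Pi(hP)$. By \eqref{o2},
\[
\int\dot P_*\ol{e_t}\,d\tau=-\int\dot P_*\ol{(P-e_t)}\,d\sigma=\int hP_*\ol{(P-e_t)}\,d\sigma .
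\]
Since $A=\int P_*\ol{e_t}\,d\tau$, it follows that $\dot A=\int hP_*\ol P\,d\sigma$. By \eqref{ode}, $\partial_t(P_*\ol P)=-i\lambda P_*\ol P-2A|P|^2$ on $\R$. This proves the first two bounds.

Next differentiate \eqref{idW} with $Z=P_*$, and use $\int\dot P_*\ol{e_t}k_z\,dm=0$. We get
\begin{align*}
\dot M(z)&=\int\big(\dot P_*\ol P+P_*\ol{\dot P}+hP_*\ol P\big)k_z\,d\sigma\\
&=\int hP_*\,\ol{(1-\Pi)(P\ol{k_z})}\,d\sigma-\int h\ol P\;\Pi(P_*k_z)\,d\sigma .
\end{align*}
So we can take $g_z=|(1-\Pi)(P\ol{k_z})|+|\Pi(P_*k_z)|$, by \eqref{reG}.
\end{proof}

We measure smoothness by the Gevrey norms
\[
\|f\|_{[\gamma]}=\sum_{n\ge0}\frac{\gamma^n}{(n!)^2}\|f^{(n)}\|_\infty,\qquad0<\gamma\le1 .
\]
They are submultiplicative. Fix a function $\beta\ge0$ supported in $[0,1]$, with $\int\beta=1$ and $\|\beta'\|_{[c]}<\infty$ for some $c>0$. We write $W^{2,2}$ for the Sobolev space, and note that $\|f\|_{C^1}+\|\tilde f\|_{C^1}\le C\|f\|_{W^{2,2}}$.

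\begin{lemma}\label{low}
Let $f$ be real and supported in $[-\Lambda,\Lambda]$. Then
\[
|\hat f(s)|+|\hat f'(s)|\le C_\Lambda\|f\|_{[\gamma]}e^{-\sqrt{\gamma|s|}} .
\]
For $T\ge1$ there is a real Schwartz function $f_T$ with spectrum in $[-T,T]$ such that
\[
\|f-f_T\|_{L^1}+\|f-f_T\|_{W^{2,2}}\le C_\Lambda\gamma^{-C}\|f\|_{[\gamma]}\,e^{-c\sqrt{\gamma T}} .
\]
\end{lemma}

\begin{proof}
Integrate by parts $n$ times in the Fourier integrals of $f$ and $\lambda f$, and use $\inf_n(n!)^2x^{-2n}\le Ce^{-x}$. For the second claim, cut off $\hat f$ smoothly between $|s|=T/2$ and $|s|=T$. Then apply Plancherel's theorem to $f-f_T$ and $\lambda(f-f_T)$.
\end{proof}

\begin{lemma}\label{dim}
If $\nu$ is a finite measure on $(0,\infty)$ with $\dim_P\nu\le d$, then there are compact sets $K_1\subset K_2\subset\dots\subset(0,\infty)$ of upper box dimension at most $d$ with $\nu((0,\infty)\setminus K_k)\to0$.
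\end{lemma}

\begin{proof}
The packing dimension of a set is the infimum of the numbers $s$ such that the set is covered by countably many sets of upper box dimension at most $s$ \cite[Chapter 3]{F}. Hence there is a compact $B_n\subset(0,\infty)$ of upper box dimension at most $d+1/n$ whose complement has measure at most $2^{-n}$. Put $K_k=\bigcap_{n\ge k}B_n$.
\end{proof}

\section{Technical preparations}

We first construct a function of high frequency which is close to $i\pi$ outside a given family of gaps.

\begin{lemma}\label{phase}
Let $0<\ell,\eta<1/2$. For each $n\in\Z$ let $J_n\subset[n\ell,(n+1)\ell]$ be an interval of length $\eta\ell$. There are functions $q\ge0$ and $F$ on $\R$ such that, with absolute constants $c$ and $C$,
\begin{enumerate}
\item[(i)] $\|q\|_{[c\eta\ell]}+\|F\|_{[c\eta\ell]}\le\exp(C\eta^{-6})$;
\item[(ii)] $e_{-T}F\in H^\infty$, where $T=c/\ell$;
\item[(iii)] $q$ vanishes outside the middle halves of the $J_n$;
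\item[(iv)] $|\re F|\le\eta+q$ everywhere, and $\im F=\pi$ wherever $q=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta_n$ be a rescaled copy of $\beta$ on the middle half of $J_n$, with integral one. For $f\in L^\infty$ put
\[
\mathcal Mf=\sum_n\Big(\int_{n\ell}^{(n+1)\ell}f\,d\lambda\Big)\beta_n .
\]
Then $f-\mathcal Mf$ has a primitive bounded by $2\ell\|f\|_\infty$. Let $\kappa(\lambda)=T\kappa_0(T\lambda)$, where $\kappa_0$ is a real even Schwartz function such that convolution with $\kappa$ preserves the frequencies in $[-T,T]$. If $c$ is small, then
\[
\|\kappa*(f-\mathcal Mf)\|_\infty\le C\ell T\|f\|_\infty\le\tfrac13\|f\|_\infty .
\]
So the equation $f=1+\kappa*(f-\mathcal Mf)$ has a real solution with $|f-1|\le1/2$. Put $g=\mathcal Mf\ge0$. The spectrum of $g-1=\kappa*(f-g)-(f-g)$ avoids $(-T,T)$. With $\gamma=c\eta\ell$ we have $\|g\|_{[\gamma]}\le C/\eta$ and $\|g'\|_{[\gamma]}\le C/(\eta^2\ell)$.

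Let $\chi$ be smooth and even, zero near $0$ and one for $|s|\ge1/2$. The Fourier multiplier $-\chi(s/T)/|s|$ has a real kernel of $L^1$ norm $C/T$. Let $g_1$ be the convolution of $g'$ with this kernel, and put $\omega=g+ig_1$. Then $\omega-1$ has spectrum in $[T,\infty)$, and $\|\omega\|_{[\gamma]}\le R$ for an integer $R$ comparable to $\eta^{-2}$. Define
\[
\mathfrak p(\zeta)=\zeta\Big(\frac{R^2+\zeta^2}{R^2+1}\Big)^{R^3},\qquad F=i\pi\big(1-\mathfrak p(\omega)\big).
\]
Since $\mathfrak p(1)=1$, $F$ is a polynomial in $\omega-1$ without constant term. This gives (ii). On the segment $[-iR,iR]$ the polynomial $\mathfrak p$ is purely imaginary, and $|\mathfrak p|\le Re^{-R/2}\le\eta/\pi$ if $R\eta^2$ is a large enough constant. Also $\|\mathfrak p(\omega)\|_{[\gamma]}\le R\,2^{R^3}$, and $\pi|\mathfrak p'|\le e^{CR^3}$ in the disc $|\zeta|\le R$. Therefore (i), (iii) and (iv) hold with $q=e^{CR^3}g$.
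\end{proof}

We now define the random measure. Put
\[
\ell_j=\exp(-e^{\sqrt j}),\qquad L_j=1/\ell_j,\qquad\eta_j=j^{-2}.
\]
In the rest of this section, $K\subset(0,\infty)$ is a nonempty compact set of upper box dimension at most $d<1$, and $\nu$ is a finite even measure on $\pm K=K\cup(-K)$. We assume that for all $j\ge j_0$ and $n\in\Z$,
\begin{equation}\label{gaps}
\begin{gathered}
{[n\ell_j,(n+1)\ell_j]}\text{ contains an open interval }J_{j,n}\\
\text{of length }\eta_j\ell_j\text{ that misses }K .
\end{gathered}
\end{equation}
We may take $j_0$ as large as we like.

Fix a level $j\ge j_0$. Among the closed intervals lying between consecutive gaps $J_{j,n}$, let $I_1,\dots,I_{N_j}$ be those that meet $K$. Then $|I_n|\le2\ell_j$ and $N_j\le L_j^{d+o(1)}$. By convolving an indicator function with a rescaled $\beta$, choose $0\le\Phi_n\le1$ equal to one within distance $\eta_j\ell_j/8$ of $I_n$ and zero beyond distance $\eta_j\ell_j/4$. The $\Phi_n$ have disjoint supports in $(0,\infty)$, and $\|\Phi_n^{(k)}\|_\infty\le(k!)^2(C/\eta_j\ell_j)^k$.

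Let $q,F$ be given by Lemma \ref{phase} for the gaps $J_{j+1,n}$ of the \emph{next} level. For $\lambda\ge0$ put
\[
h_n=\Phi_n\re F,\qquad h^{(j)}=\sum_{n=1}^{N_j}\big(\xi_n^{(j)}h_n-2\Phi_nq\big),
\]
and extend these functions evenly. The $\xi_n^{(j)}$ are independent random variables, uniform on $[0,2]$. By Lemma \ref{phase},
\begin{equation}\label{hj}
h^{(j)}\le2\eta_j\text{ on }\R,\qquad|h^{(j)}|\le2\eta_j\text{ on }\pm K,\qquad\|h^{(j)}\|_{[c\eta_{j+1}\ell_{j+1}]}\le\exp(j^C),
\end{equation}
and $h^{(j)}$ is supported within distance $3\ell_j$ of $\pm K$. In particular, $\|h^{(j)}\|_{L^1}\le\ell_j^{(1-d)/2}$ for large $j$. Define
\begin{equation}\label{sigma}
\sigma=w\,(m+\nu),\qquad w=\exp\sum_{j\ge j_0}h^{(j)} .
\end{equation}
The series converges uniformly on $\pm K$ and is locally finite elsewhere. Since $K$ is a null set, $\sigma$ is admissible and its singular part is $w\nu$. The measure $\tau=\sigma-m$ is supported in a fixed interval $[-\Lambda,\Lambda]$ and has total variation at most $C$.

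From now on $j$ is large and
\[
L_{j+3}\le t\le L_{j+4}.
\]
We freeze all random variables except $\xi=(\xi_n^{(j)})_{n}$. A quantity is called
\begin{itemize}
\item \emph{moderate} if it is at most $\exp(j^C)$ in modulus for some $C$;
\item \emph{tame} if it is at most $\exp\exp(j^C)$ for some $C$;
\item \emph{negligible} if, for every $C$, it is at most $\exp(-\exp(j^C))$ when $j$ is large.
\end{itemize}
All bounds are uniform in $t$ and in all the random variables. A tame quantity times a negligible one is negligible, and $L_{j+4}$ is tame. Moderate quantities are $L_j^{o(1)}$. Since $\log(\ell_j/\ell_{j+1})\ge e^{\sqrt j}/(2\sqrt{j+1})$, the ratios $\ell_i/\ell_{i+1}$ with $i\ge j$ exceed every moderate quantity.

Let $S$ be the closed $3\ell_{j+2}$-neighborhood of $\pm K$. Put $\Psi=\sum_{i\le j+1}h^{(i)}$ and $\gamma=c\eta_{j+2}\ell_{j+2}$. Then
\begin{equation}\label{split}
\sigma=e^\Psi(m+\nu_0),
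\end{equation}
where $\nu_0$ is a signed measure on $S$ of total variation at most $C$, which \emph{does not depend on} $\xi$. There is a moderate number $D\ge e^j$ such that
\begin{equation}\label{D}
\|h_n\|_\infty\le D,\qquad\|\Psi\|_{[\gamma]}\le D,\qquad\Po_z\Big[\sum_i|h^{(i)}|\Big]\le D\ \text{ if }\im z\ge\ell_{j+4}.
\end{equation}
For the last bound we use \eqref{hj} when $i<5j$. When $i\ge5j$ we have $\log L_i\ge(\log L_{j+4})^2$, and the terms $\Po_z[|h^{(i)}|]\le L_{j+4}\ell_i^{(1-d)/2}$ add up to at most one.

\begin{lemma}\label{tame}
There is a tame number $C_j$ such that $\|Y\|_\infty\le C_j\|Y\|_\sigma$ for all $Y\in PW_t$. The functions $P$ and $P_*$ are tame on $\R$, and $A,A',A''$ are tame.
\end{lemma}

\begin{proof}
Let $y=\ell_{j+4}\le1/t$ and $\im z=y$. By Jensen's inequality and \eqref{D},
\[
|Y(z)|^2e^{-D}\le\Po_z[|Y|^2w]\le\tfrac2y\|Y\|_\sigma^2 .
\]
By the Phragm\'en--Lindel\"of principle, $\|Y\|_\infty\le e^{ty}\sup_{\im z=y}|Y(z)|$. This proves the first claim. For $Y=P_*-1$, \eqref{o1} gives $\|Y\|_\sigma^2=-\int Y\,d\tau\le C\|Y\|_\infty$, so $P_*$ and $P$ are tame. The bounds on $A,A',A''$ follow from \eqref{ode}.
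\end{proof}

The next lemma improves the exponent in Harnack's inequality for $G$.

\begin{lemma}\label{harnack}
For all $x\in\R$ and $r\ge2\ell_j$,
\[
|G(x+2i\ell_j)|\le(r/\ell_j)^{1-c\eta_j}\,|G(x+ir)| .
\]
\end{lemma}

\begin{proof}
Let $\delta=\eta_j\ell_j/8$ and $y=\gamma/D^3$. Note that $1/y\le t$. Suppose first that $\operatorname{dist}(x,S)\ge\delta$, and let $z=x+iy$. By \eqref{D},
\begin{equation}\label{holder}
|\Psi(\lambda)-\Psi(x)|\le D\min\Big(2,\frac{|\lambda-x|}\gamma\Big)\le\frac2{\sqrt D}\Big(\frac{|\lambda-x|}y\Big)^{1/2}.
\end{equation}
Take $Z(\lambda)=\int_0^1\beta(s)e^{is(\lambda-x)/y}\,ds\in PW_t$. Then $Z(z)\ge1/e$, and by Lemma \ref{low}, $|Z(\lambda)|\le C\exp(-c\sqrt{|\lambda-x|/y})$ on $\R$. In particular, $Z$ is negligible on $S$. So \eqref{split} and \eqref{holder} give
\[
\|Z\|_\sigma^2\le Cye^{\Psi(x)} .
\]
By \eqref{holder}, $\Po_z[\Psi]\ge\Psi(x)-C$. The function $\log w-\Psi$ is supported in $S$, so
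\[
\Po_z[|\log w-\Psi|]\le\frac{2y}\delta\,\Po_{x+i\delta}[|\log w-\Psi|]\le\frac{2yD}\delta\le1 .
\]
Now \eqref{entropy} yields $|G(z)+\frac12|\le C\re G(z)$. Hence $|\arg G(z)|\le\frac\pi2-c$.

By \eqref{gaps}, every interval of length $2\ell_j$ contains an interval of length $\eta_j\ell_j/2$ consisting of such points $x$. The function $\arg G$ is harmonic and bounded by $\pi/2$. Its Poisson representation above the line $\im z=y$ therefore shows that
\[
|\arg G(z)|<\tfrac\pi2(1-c\eta_j)\qquad\text{for }\im z>\ell_j .
\]
So $G^{1/(1-c\eta_j)}$ has positive real part in the half plane $\im z>\ell_j$. By the Schwarz--Pick lemma, its modulus at $x+2i\ell_j$ is at most $(r-\ell_j)/\ell_j$ times its modulus at $x+ir$.
\end{proof}

Define $\check\xi$ by $\check\xi_n=\xi_n+1$ if $\xi_n<1$, and $\check\xi_n=\xi_n-1$ otherwise. The map $\xi\mapsto\check\xi$ preserves the distribution of $\xi$. Objects built from $\check\xi$ will carry a check.

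\begin{lemma}\label{flip}
The quantities $A+\check A$ and $A'+\check A'$ are negligible. So is $M(z)+\check M(z)$ for $\im z\ge\ell_j$.
\end{lemma}

\begin{proof}
\textbf{Step 1. The phases.} Let $T=c/\ell_{j+1}$ be as in Lemma \ref{phase}(ii). Then $(\Phi_n)_TF\in H^2$. By Lemma \ref{low}, this function differs from $\Phi_nF$ by a negligible error in $W^{2,2}$. Hence the conjugate function of $\Phi_n\re F$ is $\Phi_n\im F$, up to a negligible error in $C^1$. (This is Bedrosian's product rule.) Reflecting a function reflects its conjugate and changes the sign.

Let $S'$ be the $4\ell_{j+2}$-neighborhood of $\pm K$. On $S'\cap(0,\infty)$ we have $q=0$ and $\im F=\pi$, and at each point one $\Phi_n$ equals one while the others vanish. Since $\check\Psi-\Psi=\sum_n\pm h_n$, we conclude that
\begin{equation}\label{pi}
\exp\big(i(\check\Psi-\Psi)^{\sim}\big)+1\quad\text{is negligible in }C^1(S').
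\end{equation}

\textbf{Step 2. A band limited background.} We have $\|e^{-\Psi}-1\|_{[\gamma]}\le e^D$, and $\gamma t$ exceeds every moderate quantity. Put $\Omega=1+(e^{-\Psi}-1)_{t/2}$. By Lemma \ref{low}, $\Omega e^\Psi-1$ is negligible in $L^1$ and in $W^{2,2}$. So $\Omega>0$, and $\log\Omega+\Psi$ is negligible in $W^{2,2}$. Let
\[
Q=\exp\tfrac12\big(\log\Omega+i(\log\Omega)^{\sim}\big).
\]
Then $Q^{\pm1}-1\in H^2$, and $Q^{\pm1}$ are tame in the closed upper half plane. On $\R$ we have $Q=\Omega/\ol Q$, so the spectrum of $Q$ is bounded above by $t/2$. Thus $Q\in1+PW_{t/2}$.

It follows that $b=e_t\ol Q/Q$ is an inner function divisible by $e_{t/2}$. In particular, $b(z)$ is negligible for $\im z\ge\ell_j$. On $\R$, the derivative $b'$ is tame, and $b=e_t\exp(i\tilde\Psi)$ up to a negligible error in $C^1$. By \eqref{pi},
\begin{equation}\label{bb}
\check b/b+1\quad\text{is negligible in }C^1(S').
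\end{equation}
Put $\nu_1=|Q|^2\sigma-m$. By \eqref{split}, both $\nu_1-\nu_0$ and $\check\nu_1-\nu_0$ are negligible in total variation.

\textbf{Step 3. An integral equation.} The space $\mathcal X=Q^{-1}PW_t$ equals $H^2\cap b\ol{H^2}$. Its reproducing kernel in $L^2(m)$ is therefore
\[
\mathcal R(z,\lambda)=\big(1-b(z)\ol{b(\lambda)}\big)k_z(\lambda),
\]
which extends to real $z$ and is tame on $\R^2$. Let $X=P_*/Q\in1+\mathcal X$. It is tame by Lemma \ref{tame}. Substitute $\tau=|Q|^{-2}\nu_1+(|Q|^{-2}-1)m$ in \eqref{o1}, and use that $\int Y(Q^{-1}-1)\,dm=0$ for $Y\in PW_t$. We obtain
\begin{equation}\label{oX}
\int Y\,\ol{(X-1)}\,dm+\int Y\ol X\,d\nu_1=0\qquad\text{for all }Y\in\mathcal X .
\end{equation}
Consequently
\begin{equation}\label{eqX}
X(z)=1-\int\mathcal R(z,\lambda)X(\lambda)\,d\nu_1(\lambda).
\end{equation}
The same substitution in \eqref{idW}, with $Z=Q$, gives
\[
Q(z)W(z)=\int k_zX\ol b\,d\nu_1+\int k_z\,\ol{\big(P/Q-e_t\ol Q\big)}\,dm .
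\]
The last integral vanishes because $P/Q-e_t\ol Q\in H^2$. Since $A=\lim_{y\to\infty}yM(iy)$, we get
\begin{equation}\label{MA}
M(z)=X(z)\int k_zX\ol b\,d\nu_1,\qquad A=\int X\ol b\,d\nu_1 .
\end{equation}

\textbf{Step 4. Comparison.} By \eqref{bb}, $\check{\mathcal R}-\mathcal R$ is negligible on $S\times S$. Here we use the bound on the derivative when $|z-\lambda|\le\ell_{j+2}$, and the bound on the function otherwise. Put
\[
X^\circ(z)=1-\int\mathcal R(z,\lambda)\check X(\lambda)\,d\nu_0(\lambda).
\]
Then $X^\circ\in1+\mathcal X$ is tame on $\R$. By \eqref{eqX} for $\check X$, the difference $X^\circ-\check X$ is negligible on $S$. By the reproducing property and \eqref{oX}, for $Y\in\mathcal X$,
\[
\int Y\,\ol{(X^\circ-X)}\,(dm+d\nu_1)=\int Y\ol{X^\circ}\,d\nu_1-\int Y\ol{\check X}\,d\nu_0 .
\]
The right side is at most a negligible multiple of $\|Y\|_\infty$. For $Y=X^\circ-X$ the left side is $\|QY\|_\sigma^2$. Lemma \ref{tame} then shows that $\|X^\circ-X\|_\infty$ is negligible. Hence $\check X-X$ is negligible on $S$.

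For $\im z\ge\ell_j$, \eqref{eqX} gives $X(z)=1-\int k_zX\,d\nu_0$ up to a negligible error. So $\check X(z)-X(z)$ is negligible too. The claims about $A$ and $M$ now follow from \eqref{bb} and \eqref{MA}. Finally, $A+\check A$ is negligible on the whole interval $[L_{j+3},L_{j+4}]$ and has a tame second derivative there. By interpolation, its first derivative is negligible.
\end{proof}

\section{Constructions of potentials and proof of Theorem \ref{thm1}}

\begin{proposition}\label{prop}
Let $K\subset(0,\infty)$ be a nonempty compact set of upper box dimension at most $d<1$ that satisfies \eqref{gaps} for all large $j$. Let $\nu$ be a finite even measure on $\pm K$, and let $\varepsilon>0$. Then there is an admissible measure $\sigma$ with the following properties.
\begin{description}
\item[Singular part] It equals $f\nu$, where $|f-1|\le\varepsilon$.
\item[Decay] $|A(t)|+|A'(t)|\le t^{d/2-1+o(1)}$ as $t\to\infty$.
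\end{description}
\end{proposition}

\begin{proof}
Define $\sigma$ by \eqref{sigma}. By \eqref{hj}, the first property holds for every realization once $j_0$ is large. We show that the second holds almost surely.

We use the following inequality. If $f$ is a $C^1$ function of $\xi\in[0,2]^N$ and $p\ge2$, then
\begin{equation}\label{pisier}
\|f-\E f\|_p\le C\sqrt p\,\big\||\nabla f|\big\|_p ,
\end{equation}
with an absolute constant. For standard Gaussian variables this is the Maurey--Pisier inequality \cite[Theorem 2.2]{P}. It carries over because a uniform variable is a Lipschitz function of a Gaussian one.

Fix a large $j$ and write $N=N_j$. Expectations and $L^p$ norms are taken in $\xi$. By Lemma \ref{tame}, there is a set of $n_0\ge N$ points in $[L_{j+3},L_{j+4}]$, with $n_0$ tame, such that the maximum of $|A|+|A'|$ over this set is within $\ell_j$ of its maximum over the whole interval. Let $p=4+2\log n_0$. This number is moderate, and $n_0^{1/p}\le2$.

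Fix $t\in[L_{j+3},L_{j+4}]$ and points $x_n\in I_n$. Let $r=B\ell_j$, where $B\ge2$ will be chosen below, and put
\[
z_n=x_n+ir,\qquad\mathcal G=\max_{n\le N}|G(z_n)| .
\]
Since $|P|^2\sigma$ is even, \eqref{reG} and Lemma \ref{harnack} give
\begin{equation}\label{ldos}
\int_{\supp h_n}|P|^2d\sigma\le C\ell_j\re G(x_n+2i\ell_j)\le CrB^{-c\eta_j}\mathcal G .
\end{equation}

The derivative in $\xi_n$ is the derivative of Lemma \ref{var} with $h=h_n$. The supports of the $h_n$ are disjoint. So for $z\in\{z_1,\dots,z_N\}$, the Cauchy--Schwarz inequality and \eqref{ldos} give
\[
|\nabla M(z)|^2\le D^2\sum_n\int_{\supp h_n}|P|^2d\sigma\int_{\supp h_n}g_z^2\,d\sigma\le CD^2B^{-c\eta_j}\mathcal G^2 .
\]
By Lemma \ref{flip}, $\E M(z)=\frac12\E(M(z)+\check M(z))$ is negligible. Hence \eqref{pisier} yields
\[
\|M(z)\|_p\le\tfrac14+C\sqrt p\,DB^{-c\eta_j/2}\|\mathcal G\|_p .
\]
As $1/\eta_j=j^2$, we can choose a \emph{moderate} $B$ for which the coefficient of $\|\mathcal G\|_p$ is at most $1/4$. Then by \eqref{reG},
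\[
\|\mathcal G\|_p\le\tfrac12+N^{1/p}\max_n\|M(z_n)\|_p\le1+\tfrac12\|\mathcal G\|_p .
\]
The norm is finite, since $\mathcal G$ is continuous on the cube. Therefore $\|\mathcal G\|_p\le2$.

By Lemma \ref{var} and \eqref{ldos},
\[
|\nabla A|\le CD\sqrt N\,r\,\mathcal G,\qquad|\nabla A'|\le CD\sqrt N\,r\,(1+|A|)\,\mathcal G .
\]
By Lemma \ref{flip}, $\E A$ and $\E A'$ are negligible. So \eqref{pisier} gives $\|A\|_p\le C\sqrt p\,D\sqrt N\,r$, which is less than one. Then \eqref{pisier} and H\"older's inequality give the same bound for $\|A'\|_{p/2}$. Taking the maximum over the $n_0$ chosen points costs a factor of at most $n_0^{2/p}\le4$. Thus
\[
\E\max_{L_{j+3}\le t\le L_{j+4}}\big(|A(t)|+|A'(t)|\big)\le\exp(j^C)\sqrt{N_j}\,\ell_j .
\]
This is uniform in the frozen variables, so it also holds for the full expectation. By Markov's inequality and the Borel--Cantelli lemma, almost surely the maximum is at most $j^2\exp(j^C)\sqrt{N_j}\,\ell_j\le L_j^{d/2-1+o(1)}$ for all large $j$. Since $L_{j+4}=L_j^{1+o(1)}$, the proposition follows.
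\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Let $d=2(1-\alpha)$. We may assume $\nu\ne0$ and $\varepsilon<\nu((0,\infty))$. We work in the variable $\lambda=\sqrt E$. This change is bi-Lipschitz on compact subsets of $(0,\infty)$, so it preserves dimensions and porosity.

By Lemma \ref{dim}, there is a compact set of upper box dimension at most $d$ whose complement has measure less than $\varepsilon/2$. For $j\ge j_0$, divide each interval $[n\ell_j,(n+1)\ell_j]$ into $j^2$ equal open intervals, and remove from our set the one of least measure. The total measure removed is at most $\nu((0,\infty))\sum_{j\ge j_0}j^{-2}$, which is less than $\varepsilon/2$ for large $j_0$. The remaining compact set $K$ satisfies \eqref{gaps}. A porous set already satisfies \eqref{gaps} for large $j$, so in that case nothing has to be removed.

Apply Proposition \ref{prop} to the even measure on $\pm K$ that corresponds to $1_K\nu$ under \eqref{rho}. The potential $V=a^2+a'$ of Lemma \ref{krein} satisfies $|V(x)|\le x^{-\alpha+o(1)}$. By \eqref{rho}, $H_V\ge0$ and $\rho_s$ has the required form.
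\end{proof}

\section{Proof of Theorem \ref{thm2}}

\begin{proof}[\textbf{Proof of part (ii)}]
Let $d=2(1-\alpha)$. Take the sets $K_k$ of Lemma \ref{dim}, in the variable $\lambda$, and put $K_0=\emptyset$. Let $\nu_k$ be the even measure corresponding to the restriction of $\nu$ to $K_k\setminus K_{k-1}$. We use
\[
\sigma=m+\tau,\qquad\tau=\sum_kc_k\nu_k,
\]
where the $c_k>0$ are so small that $\int(1+\lambda^2)\,d\tau\le1$. They will be decreased further below. By \eqref{rho}, it remains to estimate $V$.

On $L^2(\tau)$ define $\mathcal T_tf=\int_0^t\langle f,e_s\rangle e_s\,ds$ and $\mathcal E_t(f,g)=\langle(1+\mathcal T_t)^{-1}f,g\rangle$. Then
\begin{gather}
\mathcal E_t(f,f)=\min_{Y\in PW_t}\big(\|Y\|_m^2+\|f-Y\|_\tau^2\big),\label{min}\\
\partial_t\mathcal E_t(f,g)=-\mathcal E_t(f,e_t)\,\mathcal E_t(e_t,g).\notag
\end{gather}
The antiunitary map $f\mapsto e_t\ol f$ commutes with $\mathcal T_t$, so $\mathcal E_t(e_t\ol f,e_t\ol g)=\mathcal E_t(g,f)$. By \eqref{o1}, $P_*=(1+\mathcal T_t)^{-1}1$ in $L^2(\tau)$. Hence
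\[
A=\mathcal E_t(1,e_t),\qquad A'=-i\,\mathcal E_t(\lambda,e_t)-A\,\mathcal E_t(1,1).
\]
Let $\mathcal F(t)=\mathcal E_t(1,1)+\mathcal E_t(\lambda,\lambda)\le1$. By the Cauchy--Schwarz inequality, $|A|$ and $|\mathcal E_t(\lambda,e_t)|$ are at most $\mathcal F$. The sum of their squares equals $-\mathcal F'$. Therefore
\[
|V(x)|+\int_x^\infty V^2\le C\mathcal F(2x),
\]
and it suffices to arrange that $\mathcal F(t)\le t^{d-1+o(1)}$.

Fix $k\ge2$, let $t$ be large, and put $\delta=t^{-1+1/k}$. Choose $0\le\Phi\le1$ equal to one on $\pm K_k$, supported within distance $\delta$ of that set, with $\|\Phi^{(n)}\|_\infty\le C_n\delta^{-n}$. Then $\|\Phi\|_{L^1}\le\delta^{1-d-o(1)}$. Put
\[
\Theta=\exp\big(-2(\Phi+i\tilde\Phi)\log t\big),\qquad Z_l=\lambda^l(1-\Theta)^2\quad(l=0,1).
\]
We have $|\Theta|\le1$, $|\Theta|=t^{-2}$ on $\pm K_k$, and $|1-\Theta|\le2|\Phi+i\tilde\Phi|\log t$. Outside a fixed interval, $\tilde\Phi$ and its derivatives are $O(\|\Phi\|_{L^1}/|\lambda|)$. It follows that $Z_l\in H^2$, $\|Z_l\|_\infty\le C_k$ and $\|Z_l\|_m^2\le t^{d-1+1/k+o(1)}$. Since $\|\tilde\Phi^{(n)}\|_\infty\le C_n\delta^{-n}\log t$, we also have $\|Z_l^{(n)}\|_\infty\le C_{n,k}(\delta^{-1}\log^2t)^n$.

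Cutting off the spectrum of $Z_l$ smoothly between $t/2$ and $t$ thus gives $Y_l\in PW_t$ with $\|Y_l\|_m\le\|Z_l\|_m$ and $\|Y_l-Z_l\|_\infty=O(t^{-2})$. In particular, $Y_l=\lambda^l+O(t^{-2})$ on $\pm K_k$. By \eqref{min},
\[
\mathcal F(t)\le t^{d-1+2/k}+C_k'\sum_{i>k}c_i\int(1+\lambda^2)\,d\nu_i\qquad\text{for }t\ge t_k .
\]
Here $t_k$ and $C_k'$ do not depend on the $c_i$, and we may assume that $t_k$ increases to infinity. Choose the $c_i$ so small that the last term is at most $1/t_{k+1}$ for every $k$. Using this bound on $[t_k,t_{k+1}]$ finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of part (i)}]
Fix $d\in(2(1-\alpha),1)$, so that $\int_x^\infty V^2\le Cx^{d-1}$, and fix $0\le\chi\in C_c^\infty(0,\infty)$.

\textbf{Step 1.} We show that for large $x$,
\begin{equation}\label{sing}
\int\chi(\sqrt E)\,u(x,E)^2\,d\rho_s(E)\le Cx^{d-1}.
\end{equation}
Write $E=\lambda^2$ and $R(x,\lambda)^2=u'^2+\lambda^2u^2$. Let $x_1>x$. On $(0,\infty)$, the spectral measure for the truncated potential $V1_{[0,x_1]}$ is $\frac2\pi\lambda^2R(x_1,\lambda)^{-2}d\lambda$. It converges vaguely to $\rho$ as $x_1\to\infty$. Let $\psi$ be the solution for the truncated potential that equals $e^{i\lambda x}$ beyond $x_1$, and put
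\[
m_+=\frac{\psi'}\psi,\qquad m_-=-\frac{u'}u,\qquad r_\pm=\frac{m_\pm-i\lambda}{m_\pm+i\lambda}.
\]
For $\lambda>0$ we have $|r_+|<1=|r_-|$. Let $g=R(x,\lambda)^2/R(x_1,\lambda)^2$. The Wronskian of $u$ and $\psi$ has modulus $R(x_1,\lambda)$, and $|\psi|^2\im m_+=\lambda$. Together with $(R^2)'=2Vuu'$, this gives
\begin{equation}\label{g}
g-1=\re\frac{2r_+r_-}{1-r_+r_-}\Big|_x,\qquad-\log g=\int_x^{x_1}\frac{V(x')}\lambda\im r_-(x')\,dx' .
\end{equation}

Now let $\lambda=s+iy$, with $0<y\le1$ and $s$ in a compact subinterval of $(0,\infty)$ containing $1$ and $\supp\chi$. The $m_\pm$ are Herglotz functions of $E$, so the $r_\pm$ are bounded. They satisfy
\[
r_\pm'=\mp2i\lambda r_\pm\pm\frac V{2i\lambda}(1-r_\pm)^2,\qquad r_+(x_1)=0 .
\]
Hence for $x\le x'\le x_1$,
\[
|r_\pm(x')|\le Cy^{-1}e^{-yx'}+C\int_{x/2}^\infty e^{-2y|x'-x''|}|V(x'')|\,dx'' .
\]
By the Cauchy--Schwarz and Young inequalities,
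\[
|r_\pm(x)|\le Cy^{-2}x^{(d-1)/2},\qquad\int_x^{x_1}|V(x')|\sup_s|r_-(x')|\,dx'\le Cy^{-3}x^{d-1}.
\]
In particular, $m_\pm(x)$ are close to $i\lambda$ at $\lambda=1+i$. The Herglotz representation then gives $|m_\pm|\le C/y$ and $\im m_\pm\ge cy$. Therefore
\[
\frac1{|1-r_+r_-|}=\frac{|m_++i\lambda|\,|m_-+i\lambda|}{2|\lambda|\,|m_++m_-|}\le Cy^{-3}.
\]

If $f$ is analytic in this rectangle and continuous up to the real axis, then Stokes' formula with an almost analytic extension of $\chi$ gives
\[
\Big|\int\chi f\,d\lambda\Big|\le C\int_0^1y^7\sup_s|f(s+iy)|\,dy .
\]
Applying this to both expressions in \eqref{g}, we obtain
\[
\int\chi\,(g-1-\log g)\,d\lambda\le Cx^{d-1},
\]
uniformly in $x_1$. Since $g\le2+C(g-1-\log g)$, the measure $\chi g\,d\lambda$ is at most $2\chi\,d\lambda$ plus a positive measure of mass $Cx^{d-1}$. As $x_1\to\infty$, it converges to $\frac\pi2\chi\lambda^{-2}R(x,\lambda)^2d\rho$. So the singular part of this limit has mass at most $Cx^{d-1}$, which proves \eqref{sing}.

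\textbf{Step 2.} Let $I\subset(0,\infty)$ be a compact interval and $0<\varepsilon<1$. By \eqref{sing}, $\int_I\|u(\cdot,E)\|^2_{L^2(0,L)}\,d\rho_s\le CL^d$ for $L\ge1$. By the Borel--Cantelli lemma, the restriction of $\rho_s$ to $I$ is carried by the union of the sets
\[
B_n=\big\{E\in I:\ \|u(\cdot,E)\|^2_{L^2(0,L)}\le L^{d+\varepsilon}\text{ for }L=2^n,2^{n+1},\dots\big\}.
\]
Choose $c_0>0$ with $V+c_0\ge1$, and write $\kappa=\sqrt{E+c_0}$. For $E_0\in B_n$ and $\kappa_0=\sqrt{E_0+c_0}$, put
\[
\phi(E)=\frac1L\int_0^L\beta(x/L)\sin(\kappa_0x)\,\frac{\sin\kappa x}\kappa\,dx .
\]
The solution $u(x,E)$ is obtained from $\kappa^{-1}\sin\kappa x$ by an invertible Volterra operator that does not depend on $E$ \cite[Chapter 1]{M}. Hence $\phi(E)=\int_0^Lf(x)u(x,E)\,dx$ for some $f\in L^2(0,L)$. By Parseval's identity, for large dyadic $L$,
\[
c\le|\phi(E_0)|^2\le L^{d+\varepsilon}\int|\phi|^2d\rho .
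\]
On the support of $\rho$ we have $|\phi(E)|\le C_k(1+L|\kappa-\kappa_0|)^{-k}$ for every $k$. Also $\int(1+E^2)^{-1}d\rho<\infty$. It follows that
\[
\rho\big([E_0-L^{\varepsilon-1},E_0+L^{\varepsilon-1}]\big)\ge cL^{-d-\varepsilon}.
\]
So a $3L^{\varepsilon-1}$-separated subset of $B_n$ has at most $CL^{d+\varepsilon}$ points. The upper box dimension of $B_n$ is therefore at most $(d+\varepsilon)/(1-\varepsilon)$. Since $I$, $\varepsilon$ and $d>2(1-\alpha)$ were arbitrary, $\dim_P\rho_s\le2(1-\alpha)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} R. Bessonov and S. Denisov, Zero sets, entropy, and pointwise asymptotics of orthogonal polynomials, \emph{J. Funct. Anal.} 280 (2021); arXiv:1911.11280.

\bibitem{CK} M. Christ and A. Kiselev, Absolutely continuous spectrum for one-dimensional Schr\"odinger operators with slowly decaying potentials: some optimal results, \emph{J. Amer. Math. Soc.} 11 (1998), 771--797.

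\bibitem{CLL} J. Chu, W. Liu and K. Lyu, Optimal bounds for embedded eigenvalues of one-dimensional discrete Schr\"odinger operators with decaying potentials, arXiv:2609.03224.

\bibitem{DKi} P. Deift and R. Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, \emph{Comm. Math. Phys.} 203 (1999), 341--347.

\bibitem{D03} S. Denisov, On the coexistence of absolutely continuous and singular continuous components of the spectral measure for some Sturm--Liouville operators with square summable potential, \emph{J. Differential Equations} 191 (2003), 90--104.

\bibitem{D06} S. Denisov, Continuous analogs of polynomials orthogonal on the unit circle and Krein systems, \emph{Int. Math. Res. Surv.} (2006); arXiv:0908.4049.

\bibitem{DK} S. Denisov and A. Kiselev, Spectral properties of Schr\"odinger operators with decaying potentials, \emph{Proc. Sympos. Pure Math.} 76, Part 2 (2007); arXiv:math/0509668.

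\bibitem{DKu} S. Denisov and S. Kupin, On the singular spectrum of Schr\"odinger operators with decaying potential, \emph{Trans. Amer. Math. Soc.} 357 (2005), 1525--1544.

\bibitem{F} K. Falconer, \emph{Fractal Geometry: Mathematical Foundations and Applications}, 2nd ed., Wiley, 2003.

\bibitem{JL} S. Jitomirskaya and W. Liu, Noncompact complete Riemannian manifolds with dense eigenvalues embedded in the essential spectrum of the Laplacian, \emph{Geom. Funct. Anal.} 29 (2019), 238--257.

\bibitem{KS} R. Killip and B. Simon, Sum rules and spectral measures of Schr\"odinger operators with $L^2$ potentials, \emph{Ann. of Math.} 170 (2009), 739--782.

\bibitem{Ki} A. Kiselev, Imbedded singular continuous spectrum for Schr\"odinger operators, \emph{J. Amer. Math. Soc.} 18 (2005), 571--603.

\bibitem{KR} T. Kriecherbauer and C. Remling, Finite gap potentials and WKB asymptotics for one-dimensional Schr\"odinger operators, \emph{Comm. Math. Phys.} 223 (2001), 409--435.

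\bibitem{LL} W. Liu and K. Lyu, One dimensional discrete Schr\"odinger operators with resonant embedded eigenvalues, arXiv preprint, July 2022.

\bibitem{LO} W. Liu and D. C. Ong, Sharp spectral transition for eigenvalues embedded into the spectral bands of perturbed periodic operators, \emph{J. Anal. Math.} 141 (2020), 625--661.

\bibitem{M} V. A. Marchenko, \emph{Sturm--Liouville Operators and Applications}, Birkh\"auser, 1986.

\bibitem{N} S. N. Naboko, Dense point spectra of Schr\"odinger and Dirac operators, \emph{Theoret. and Math. Phys.} 68 (1986), 646--653.

\bibitem{P} G. Pisier, Probabilistic methods in the geometry of Banach spaces, in \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986, 167--241.

\bibitem{R98} C. Remling, The absolutely continuous spectrum of one-dimensional Schr\"odinger operators with decaying potentials, \emph{Comm. Math. Phys.} 193 (1998), 151--170.

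\bibitem{R00} C. Remling, Bounds on embedded singular spectrum for one-dimensional Schr\"odinger operators, \emph{Proc. Amer. Math. Soc.} 128 (2000), 161--171.

\bibitem{S} B. Simon, Some Schr\"odinger operators with dense point spectrum, \emph{Proc. Amer. Math. Soc.} 125 (1997), 203--208.

\end{thebibliography}

\end{document}
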